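\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Sol}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Yang-Mills with finite energy on curved space-times]{Global well-posedness of the Yang-Mills equations with finite energy on globally hyperbolic space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on every smooth globally hyperbolic space-time of dimension $3+1$, the Yang-Mills equations with compact gauge group are globally well posed for data of locally finite energy. This was known on Minkowski space by a theorem of Klainerman and Machedon, while the results of Chru\'sciel and Shatah and of Ghanem on curved space-times need at least one more derivative. We also show that the solution is unique, up to gauge, among all weak solutions having one locally square integrable derivative in space-time. The proofs use the residual freedom in the temporal gauge, null structure, and a gauge covariant Strichartz estimate.
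\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth globally hyperbolic Lorentzian manifold of dimension four, and let $G$ be a compact Lie group, realized as a group of unitary matrices, with Lie algebra $\mathfrak g$. The Yang-Mills Lagrangian of a connection $A$ on a principal $G$-bundle over $M$ is
$$
  \mathcal L = -\frac14 \angles{F_{\mu\nu},F^{\mu\nu}}, \qquad F_{\mu\nu} = \partial_\mu A_\nu - \partial_\nu A_\mu + [A_\mu,A_\nu].
$$
We write $D_\mu = \partial_\mu + [A_\mu,\cdot\,]$, and denote by $d_A$ the covariant exterior derivative and by $d_A^*$ its formal adjoint. The field equations are
\begin{equation}\label{YM}
  d_A^* F = 0.
\end{equation}
Together with the Bianchi identity they say that $\Dir_A F = 0$, where $\Dir_A = d_A + d_A^*$ acts on forms of all degrees. Solutions are mapped to solutions by the gauge transformations
$$
  A \to U \cdot A = UAU^{-1} - dU\,U^{-1}, \qquad F \to UFU^{-1}.
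$$

Fix a smooth spacelike Cauchy surface $\Sigma$. By \cite{BS}, we can write $M = \R \times \Sigma$ with $g = -n^2dt^2 + h_t$, where the level sets of $t$ are Cauchy surfaces and $\Sigma = \{t=0\}$. Since \eqref{YM} is conformally invariant, we may and do assume
$$
  g = -dt^2 + h_{jk}(t,x)\,dx^j dx^k.
$$
Latin indices are spatial and are raised with $h$. We identify the bundle with the pull-back of its restriction to $\Sigma$, use only trivializations independent of $t$, and call $A$ \emph{temporal} if $A_0=0$. The Cauchy data $(a,e)$ are the initial values of $A_j$ and $E_j = F_{0j}$. They are always assumed to obey the Gauss constraint
\begin{equation}\label{Gauss}
  \dv e + [a^j,e_j] = 0,
\end{equation}
where $\dv$ is the divergence of $h$. With $\sqrt h = \sqrt{\det h}$, the energy and momentum densities are $\mathfrak e = \frac12\sqrt h\,(\angles{E_j,E^j} + \frac12\angles{F_{jk},F^{jk}})$ and $\mathfrak p^j = -\sqrt h\,\angles{F^{jk},E_k}$. For smooth solutions,
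\begin{equation}\label{Energy}
  \abs{\partial_t \mathfrak e + \partial_j \mathfrak p^j} \le C\mathfrak e, \qquad \abs{\mathfrak p}_h \le \mathfrak e,
\end{equation}
where $C$ is locally bounded and depends only on $h$. The natural data space is therefore $H^1_{\rm loc} \times L^2_{\rm loc}$.

On Minkowski space, global existence is due to Eardley and Moncrief \cite{EM} for $H^2 \times H^1$ data and to Klainerman and Machedon \cite{KM95} for finite energy; other proofs of the latter result are given in \cite{Oh,OT}. Chru\'sciel and Shatah \cite{CS} obtained global existence on general globally hyperbolic space-times for regular data. Ghanem \cite{Gh} gave a continuation argument which needs the curvature and its first covariant derivatives in $L^2$, one derivative more than the energy provides. At finite energy, Nicolas and Taujanskas \cite{NT} recently treated the abelian Maxwell-scalar field system on the Einstein cylinder, with some loss of regularity, by patching conformal copies of Minkowski space. To our knowledge the finite-energy problem for \eqref{YM} on a general space-time has remained open. We solve it here, with no loss of regularity and no assumption on the size of the data, the bundle, or the geometry at infinity. Matter fields are not considered.

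The scheme is the one used by Selberg and Tesfahun \cite{ST} for the Chern-Simons-Higgs equations. One works in a gauge in which the evolution is causal, and finds null structure after splitting the potential into divergence-free and curl-free parts. One then spends the remaining gauge freedom on an elliptic condition at the initial time, so that the life span depends only on the energy. We use the temporal gauge rather than the Lorenz gauge, where the known estimates for the non-abelian potential lose regularity \cite{ST16}. The splitting in temporal gauge is as in Tao \cite{Tao}. Combining a small data theorem with Uhlenbeck's lemma and an extension of the data is as in Oh and Tataru \cite{OT}.

We also prove uniqueness, up to gauge, in the class $H^1_{\rm loc}(M)$. This class is scale invariant, refers to no foliation or gauge, and contains the energy class. Earlier unconditional uniqueness theorems at this regularity concern the energy class on Minkowski space in a fixed gauge; see \cite{MN,Pe} for abelian systems and \cite{Te} for \eqref{YM} in Lorenz gauge. As in \cite{MN}, we measure the difference of two solutions below the energy regularity.

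We write $L^pY$ for $L^p_t(Y_x)$, and $u[t] = (u(t),\partial_t u(t))$. The spaces $W^{s,p}$ are Bessel potential spaces, $L^{p,q}$ are Lorentz spaces, and $H^\infty = \bigcap_k H^k$. The flat Laplacian on $\R^3$ is $\Delta$, and $\Delta_h$ is the scalar Laplacian of $h$. The inhomogeneous Littlewood-Paley decomposition in $x$ is $f = \sum_\lambda f_\lambda$, $\lambda = 1,2,4,\dots$. Finally, $I^\pm$ and $J^\pm$ are the chronological and causal futures and pasts.

\section{Main results}

A \emph{past domain over $t_0$} is a relatively open set $O \subset \{t \ge t_0\}$ which contains, along with any point $q$, the compact set $J^-(q) \cap \{t \ge t_0\}$. A \emph{weak solution} on $O$ with data $(a,e)$ is a connection $A \in H^1_{\rm loc}(O)$, the regularity being understood up to $t=t_0$, such that $A_j$ has trace $a_j$ at $t=t_0$ and
\begin{equation}\label{Weak}
  \int_O \angles{F,d_A\varphi}_g \, dv_g = \int_{t=t_0} \angles{e^j,\varphi_j} \, dv_h
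\end{equation}
for all smooth one-forms $\varphi$ with compact support in $O$. Since $H^1 \subset L^4$ in four dimensions, \eqref{Weak} extends to compactly supported $\varphi \in H^1$. The definition is thus invariant under gauge transformations $U \in H^2_{\rm loc}(O)$ with $U=1$ at $t=t_0$. Negative times are treated by reversing $t$.

We begin with small data on an almost flat background. A \emph{model metric} is a smooth metric $-dt^2+h$ on $S = [-2,2] \times \R^3$ such that
$$
  h_{jk} = \delta_{jk} \quad \text{for $\abs{x} \ge 4$}, \qquad \norm{h_{jk}-\delta_{jk}}_{C^N(S)} \le \eta.
$$
Here $N$ is a large and $\eta$ a small absolute constant. All estimates are uniform over model metrics.

\begin{theorem}\label{ThmSmall}
There is $\varepsilon > 0$ such that, for every model metric, one can assign to all data on $\R^3$ with $\norm{a}_{H^1} + \norm{e}_{L^2} < \varepsilon$ a temporal solution
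$$
  A \in C([-2,2];H^1) \cap C^1([-2,2];L^2)
$$
depending continuously on $(a,e)$. Those data which belong to $H^\infty$ are dense, and for them $A$ is smooth and
\begin{equation}\label{CovStr}
  \norm{w}_{L^4(S)} \le C \norm{\Dir_A^2 w}_{L^{4/3}(S)}
\end{equation}
for all $\mathfrak g$-valued forms $w \in C_c^\infty(S)$ vanishing near $t=2$, with $C$ independent of $A$.
\end{theorem}

This is proved in Section \ref{SecLWP}. A solution on a past domain in $M$ will be called \emph{admissible} if, near each point, it is the restriction of a solution from Theorem \ref{ThmSmall}. By this we mean that a smooth $t$-independent choice of trivialization and spatial coordinates, a time translation and a dilation identify a neighborhood of the point with an open subset of the interior of $S$, the metric with a constant multiple of a model metric, and the two solutions with each other. Admissible solutions are temporal weak solutions, and by approximation they satisfy \eqref{Energy}.

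\begin{theorem}\label{ThmUnique}
Let $A$ be an admissible solution and $A'$ a weak solution on a past domain $O$ over $t_0$, with the same data. Then $A' = U \cdot A$ for a gauge transformation $U \in H^2_{\rm loc}(O)$ with $U=1$ at $t=t_0$. If $A'$ is temporal, then $A'=A$.
\end{theorem}

This is proved in Section \ref{SecUnique}. In the rest of the present section we deduce the global result. The first step is to show that the size of the region of existence depends on the data only through the energy. We need the following theorem and a lemma on localization of data.

\begin{theorem}\label{ThmUhl} \emph{(Uhlenbeck \cite{Uh}.)}
Let $B$ be the Euclidean unit ball in dimension $3$ or $4$. If $A \in H^1(B)$ and $\norm{F}_{L^2(B)}$ is small enough, there is $U \in H^2(B;G)$ such that $U \cdot A$ has zero Euclidean divergence, has zero normal component on $\partial B$, and satisfies $\norm{U \cdot A}_{H^1(B)} \lesssim \norm{F}_{L^2(B)}$.
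\end{theorem}

\begin{lemma}\label{LemExt}
Fix a model metric and $1 < r_1 < r_2 < 2$. For data $(a,e) \in H^1 \times L^2$ on $\{\abs{x}<r_2\}$ there are data $(\bar a,\bar e)$ on $\R^3$ which agree with $(a,e)$ for $\abs{x}<r_1$, depend continuously on $(a,e)$, and satisfy
$$
  \norm{\bar a}_{H^1} + \norm{\bar e}_{L^2} \le C(r_1,r_2)\left(\norm{a}_{H^1} + \norm{e}_{L^2}\right).
$$
If $(a,e)$ is smooth, then $(\bar a,\bar e) \in H^\infty$.
\end{lemma}

\begin{proof}
In terms of $\mathcal E^j = \sqrt h\, e^j$, the constraint reads $\partial_j \mathcal E^j + [a_j,\mathcal E^j] = 0$. Take cutoffs $\chi_1,\chi_2$ supported in $\abs{x}<r_2$, with $\chi_1=1$ for $\abs{x} \le r_1$ and $\chi_2=1$ on the support of $\chi_1$. Put $\bar a = \chi_2 a$. The pair $(\bar a,\chi_1\mathcal E)$ violates the constraint by $\mathcal E^j\partial_j\chi_1 \in L^2$. In polar coordinates $x = \rho\omega$, solve for almost every $\omega$
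$$
  \partial_\rho f + [\omega^j \bar a_j, f] = -\rho^2 \mathcal E^j\partial_j\chi_1, \qquad f = 0 \quad\text{for $\rho \le r_1$},
$$
and set $\bar{\mathcal E}^j = \chi_1\mathcal E^j + \rho^{-2}\omega^j f$. The constraint now holds. Parallel transport is an isometry, so $\sup_\rho \abs{f} \lesssim \int_{r_1}^{r_2} \abs{\mathcal E(\rho\omega)}\,d\rho$, which gives the $L^2$ bound. If $a_n \to a$ in $H^1$, the parallel transports converge on almost every ray along a subsequence, and continuity follows by dominated convergence. The last claim holds because $f$ is then smooth and independent of $\rho$ for $\rho \ge r_2$.
\end{proof}

\begin{theorem}\label{ThmLocal}
Fix $p \in M$, spatial coordinates centered at $p$ with $h_{jk}(p) = \delta_{jk}$, and numbers $0<\kappa<1/10$ and $\mathcal I < \infty$. For all sufficiently small $r>0$ and all $t_0 \in [t(p)-r,t(p)]$, the following holds. Any $H^1 \times L^2$ data on the ball
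$$
  B_r = \{t=t_0,\ \abs{x} < (1+4\kappa)r\} \qquad \text{with} \quad \int_{B_r} \mathfrak e \, dx < \mathcal I
$$
have an admissible solution on the past domain
$$
  O_r = I^-(q) \cap \{t \ge t_0\} \ni p, \qquad q = (t_0+(1+\kappa)r,0).
$$
It depends continuously on the data, locally in $C H^1 \cap C^1 L^2$, and is smooth if the data are.
\end{theorem}

\begin{proof}
Rescale by $A \to rA(t_0+rt,rx)$, which multiplies the energy by $r$. Cutting off $h_{jk}(t_0+rt,rx)-\delta_{jk}$ in the region $3 \le \abs{x} \le 4$ gives a model metric if $r$ is small. The rescaled $O_r$ lies in $\{0 \le t < 2,\ \abs{x} < 1+2\kappa\}$, since the speed of light is $1+O(r)$.

Theorem \ref{ThmUhl} gives $U(x) \in H^2$ with $\norm{U \cdot a}_{H^1} \lesssim (r\mathcal I)^{1/2}$ on the rescaled ball. In three dimensions $U$ is continuous, so it is an $H^2$ limit of smooth $G$-valued maps. We may therefore take $U$ smooth, and use the same $U$ for all nearby data. Extend the transformed data by Lemma \ref{LemExt}, with $r_1 = 1+3\kappa$ and $r_2 = 1+4\kappa$. For small $r$, Theorem \ref{ThmSmall} applies. Restrict the solution to $O_r$ and undo $U$ and the scaling. Each step is continuous and preserves smoothness, and by Theorem \ref{ThmUnique} the result does not depend on the choices made.
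\end{proof}

Since no uniformity is assumed on $\Sigma$, we cannot advance by time slabs. Instead we continue the solution across a well-chosen point, found by Calabi's barrier argument.

\begin{lemma}\label{LemTouch}
Let $Z$ be a nonempty, relatively closed subset of a past domain $O$. There are $p \in Z$ and a smooth function $\tau$ near $p$ in $M$ such that, in local coordinates,
$$
  \tau(p)=0, \qquad \partial_t\tau > \abs{d_x\tau}_h, \qquad \tau(z) \ge \abs{z-p}^2 \quad \text{for $z \in Z$ near $p$}.
$$
\end{lemma}

\begin{proof}
On a globally hyperbolic space-time the Lorentzian distance $\ell$ is finite, continuous and realized by geodesics \cite{BEE}. Choose $q \in O$ in the chronological future of a point of $Z$, and let $p$ maximize $\ell(\cdot,q)$ on the compact set $Z \cap J^-(q)$. Then $\ell(p,q)>0$. Take $q' \ne p$ on a maximizing geodesic from $p$ to $q$, so close to $p$ that $\ell(\cdot,q')$ is smooth near $p$, with timelike gradient. For $z \in Z$ near $p$,
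$$
  \ell(z,q') + \ell(q',q) \le \ell(z,q) \le \ell(p,q) = \ell(p,q') + \ell(q',q).
$$
So $\tau(z) = \ell(p,q') - \ell(z,q') + \abs{z-p}^2$ has the required properties.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{ThmGlobal}
Let $(M,g)$ be any smooth globally hyperbolic space-time of dimension four. For all data $(a,e) \in H^1_{\rm loc}(\Sigma) \times L^2_{\rm loc}(\Sigma)$ satisfying \eqref{Gauss}, the equations \eqref{YM} have a global temporal solution
$$
  A \in C(\R;H^1_{\rm loc}(\Sigma)) \cap C^1(\R;L^2_{\rm loc}(\Sigma)).
$$
The map from data to solution is continuous in these topologies, and smooth data give smooth solutions. Every weak solution $A' \in H^1_{\rm loc}(M)$ with the same data is gauge equivalent to $A$, and equals $A$ if it is temporal.
\end{theorem}

\begin{proof}
It suffices to consider $t \ge 0$. Let $\Omega$ be the union of all past domains over $0$ which carry an admissible solution with the given data. By Theorem \ref{ThmUnique} these solutions fit together to an admissible solution $A$ on $\Omega$, and $\Sigma \subset \Omega$ by Theorem \ref{ThmLocal}. Suppose that $Z = \{t \ge 0\} \setminus \Omega$ is nonempty, and take $p,\tau$ from Lemma \ref{LemTouch}. Then $t(p)>0$.

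Let $\chi \ge 0$ be a cutoff with small support which equals $1$ near $p$. Then $\operatorname{supp}\chi \cap \{\tau<0\} \subset \Omega$, and $\operatorname{supp} d\chi \cap \{\tau \le 0\}$ is a compact subset of $\Omega$. Let $\beta \colon \R \to [0,1]$ be smooth, nonincreasing and supported in $(-\infty,0)$. Since $\mathfrak e\,\partial_t\tau + \mathfrak p^j\partial_j\tau \ge 0$, we get from \eqref{Energy}
$$
  \frac{d}{dt}\int \chi\beta(\tau)\mathfrak e\,dx \le C\int \chi\beta(\tau)\mathfrak e\,dx + C,
$$
with $C$ independent of $\beta$. The integral vanishes at early times. Applying Gr\"onwall's inequality and letting $\beta$ increase to the indicator function of $(-\infty,0)$, we find $\mathcal I<\infty$ such that
$$
  \sup_t \int_{\{x \colon \tau(t,x)<0\}} \chi\,\mathfrak e\,dx < \mathcal I.
$$

Choose $\kappa \in (0,1/10)$ with $(1+4\kappa)\abs{d_x\tau(p)}_h < \partial_t\tau(p)$, and put $t_0 = t(p)-r$. For small $r$, Taylor's formula gives $\tau<0$ on the closure of $B_r$. So $A$ induces data on $B_r$ with energy less than $\mathcal I$, and Theorem \ref{ThmLocal} gives a solution on $O_r$. By Theorem \ref{ThmUnique} it agrees with $A$ on $\Omega \cap O_r$, which is a past domain over $t_0$. Hence $A$ extends to the past domain $\Omega \cup O_r$, which contains $p$. This contradiction proves existence, and uniqueness follows from Theorem \ref{ThmUnique}.

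Next let $(a_n,e_n) \to (a,e)$, and let $Z$ be the set of points of $\{t \ge 0\}$ having no neighborhood on which $A_n \to A$ in $CH^1 \cap C^1L^2$. This set is closed, and it misses $\Sigma$ by Theorem \ref{ThmLocal}. If it were nonempty, choose $p$ and $B_r$ as above; the energy bound is now automatic, since $A$ is global. The data induced on $B_r$ converge, so the solutions converge near $p$ by Theorems \ref{ThmLocal} and \ref{ThmUnique}, a contradiction. For smooth data, the same argument applies with $Z$ the singular support of $A$.
\end{proof}

\section{Linear and bilinear estimates}

Fix a model metric, and put $P = \partial_t^2-\Delta_h$. In this section and the next, a smooth function on $J \times \R^3$, where $J \subset [-2,2]$ is an interval, means an element of $C^\infty(J;H^\infty)$. It suffices to state the estimates for such functions, and the constants do not depend on $J$. Set
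$$
  \norm{u}_X = \norm{u}_{L^\infty H^1} + \norm{\partial_t u}_{L^\infty L^2} + \norm{Pu}_{L^1L^2}.
$$
For $s \in J$, the energy inequality gives $\norm{u}_X \lesssim \norm{u[s]}_{H^1 \times L^2} + \norm{Pu}_{L^1L^2}$. Multiplication by metric coefficients is bounded on $X$, and the commutator of $P$ with a spatial Fourier multiplier of order $m$ is a spatial operator of order $m+1$. We use the Strichartz estimates for variable coefficients \cite{Ka,MSS,Ta}:
\begin{gather}
  \label{Str1}
  \norm{u}_{L^4W^{1/2,4}} + \norm{u}_{L^3L^{18}} \lesssim \norm{u}_X,
  \\
  \label{Str2}
  \norm{u}_{L^4_{t,x}} + \sup_{t \in J}\norm{u[t]}_{\mathcal H} \lesssim \norm{u[s]}_{\mathcal H} + \norm{Pu}_{L^{4/3}_{t,x} + L^1H^{-1/2}},
\end{gather}
where $\mathcal H = H^{1/2} \times H^{-1/2}$.

We also need the geometric optics construction of Lax \cite[Chapter VIII]{Tay}, with only the leading amplitude retained. Let $k \in \{1,2\}$ and let $u$ be a free wave, that is, $Pu=0$. Then $u$ is the sum of a remainder $u_{\rm rem}$ and four terms of the form
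\begin{equation}\label{Lax}
  Tf(t,x) = \int e^{i\phi(t,x,\xi)}\alpha(t,x,\xi/\abs{\xi})\widehat f(\xi)\,d\xi,
\end{equation}
where $\widehat f$ is supported in $\abs{\xi} \ge 1$ and
$$
  \norm{f}_{H^k} + \sup_t\norm{u_{\rm rem}[t]}_{H^{k+1} \times H^k} \lesssim \norm{u[s]}_{H^k \times H^{k-1}}.
$$
The phase is homogeneous of degree one in $\xi$, and solves $\partial_t\phi = \pm\abs{d_x\phi}_h$ with $\phi = x\cdot\xi$ at $t=s$. For $\abs{\xi}=1$ we have $\alpha = O(1)$ and $\phi = x\cdot\xi \pm (t-s) + O(\eta)$, with as many derivatives as we need if $N$ is large. At fixed $t$, such operators are bounded on $L^2$.

By Duhamel's formula, any $u$ is the sum of a free wave and $\int_J 1_{t>s}u_s\,ds$, where $u_s$ is the free wave with $u_s[s] = (0,Pu(s))$. First derivatives can be taken under the integral sign, since $u_s(s)=0$. By Minkowski's inequality, this reduces the bilinear estimates below to the case of free waves.

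\subsection{The null form estimate}
Estimates for the null forms $Q_{jk}(u,v) = \partial_j u\,\partial_k v - \partial_k u\,\partial_j v$ originate in \cite{KM93}, and were extended to variable coefficients in \cite{So,SS}. We include a proof of the version we need. The method, which pairs plane waves with the energy flux through their level sets, is taken from \cite{KRS}.

\begin{lemma}\label{LemNull}
For a spatial one-form $u$ and a function $v$,
$$
  \norm{u^j\partial_j v}_{L^2_{t,x}} \lesssim \left(\norm{u}_X + \norm{\dv u}_{L^\infty H^1}\right)\norm{v}_X.
$$
\end{lemma}

\begin{proof}
Put $V^j = \sqrt h\,u^j$ and $\Psi^{jk} = (1-\Delta)^{-1}(\partial_jV^k-\partial_kV^j)$. Then
$$
  V^j = \partial_k\Psi^{jk} + (1-\Delta)^{-1}\left(V^j - \partial_j(\sqrt h\,\dv u)\right),
$$
and the last term is controlled in $L^\infty H^2 \subset L^\infty_{t,x}$. Moreover, $\Psi^{jk}$ is antisymmetric, and $\norm{\Psi[s]}_{H^2 \times H^1} + \norm{P\Psi}_{L^1H^1} \lesssim \norm{u}_X$. So it is enough to show
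$$
  \norm{Q_{jk}(\Psi,v)}_{L^2_{t,x}} \lesssim \norm{\Psi[s]}_{H^2 \times H^1}\norm{v}_X
$$
for a free wave $\Psi$. Apply \eqref{Lax} at the $H^2$ level. The gradient of the remainder is bounded, and so are the terms where the derivative falls on $\alpha$, because $\|\widehat f\|_{L^1} \lesssim \norm{f}_{H^2}$. Writing $\phi_\omega = \phi(t,x,\omega)$, we are left with
$$
  \int_{\mathbb S^2} \alpha\, f_\omega(\phi_\omega)\,Q_{jk}(\phi_\omega,v)\,d\omega,
  \qquad
  f_\omega(\sigma) = i\int_0^\infty e^{i\rho\sigma}\widehat f(\rho\omega)\rho^3\,d\rho.
$$
By Plancherel's theorem, $\int\norm{f_\omega}_{L^2(\R)}d\omega \lesssim \norm{f}_{H^2}$. It remains to prove
\begin{equation}\label{Flux}
  \norm{f_\omega(\phi_\omega)Q_{jk}(\phi_\omega,v)}_{L^2_{t,x}} \lesssim \norm{f_\omega}_{L^2(\R)}\norm{v}_X.
\end{equation}
We may take $v$ real. Then
$$
  \tfrac12\partial_t\left((\partial_tv)^2+\abs{d_xv}_h^2\right) - \partial_j\left(h^{jk}\partial_kv\,\partial_tv\right) = Pv\,\partial_tv + O(\abs{\partial_{t,x}v}^2).
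$$
Multiply by $\beta(\phi_\omega)$, where $\beta(\sigma) = \int_{-\infty}^\sigma\abs{f_\omega}^2$, and integrate by parts. With $\nu = d_x\phi_\omega/\abs{d_x\phi_\omega}_h$, the eikonal equation gives
$$
  \iint \abs{f_\omega(\phi_\omega)}^2\abs{d_x\phi_\omega}_h\abs{d_xv \mp \nu\,\partial_tv}_h^2\,dx\,dt \lesssim \norm{\beta}_{L^\infty}\norm{v}_X^2.
$$
This implies \eqref{Flux}, since $d_x\phi_\omega \wedge d_xv = d_x\phi_\omega \wedge (d_xv \mp \nu\,\partial_tv)$.
\end{proof}

\subsection{An estimate for time integrals}
The curl-free part of the potential is obtained by integrating the Gauss constraint in time. As in \cite{Tao}, we handle it by norms in which the time integration is performed first. The linear estimate \eqref{Square} below is a Lorentz space version of a square function estimate from \cite{MSS}.

\begin{lemma}\label{LemTime}
For $t_1,t_2 \in J$,
$$
  \norm{\int_{t_1}^{t_2}u\,\partial_tv\,dt}_{L^{3,1}(\R^3)} \lesssim \norm{u}_X\norm{v}_X.
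$$
\end{lemma}

\begin{proof}
Let $Y = L^{6,2}_x(L^2_t)$, and let $T_\lambda$ be an operator \eqref{Lax} with a smooth radial cutoff to $\abs{\xi} \sim \lambda$ inserted. We claim that
\begin{equation}\label{Square}
  \norm{T_\lambda f}_Y \lesssim \lambda^{1/2}\norm{f}_{L^2}.
\end{equation}
Let $K(z,z')$ be the kernel of $T_\lambda T_\lambda^*$, where $z=(t,x)$, and put $d = \abs{z-z'}$. In polar coordinates $\xi = \rho\omega$, its phase is $\rho\Phi(\omega)$, where
$$
  \Phi(\omega) = \phi(z,\omega)-\phi(z',\omega) = (x-x')\cdot\omega \pm (t-t') + O(\eta d),
$$
with the same error bound for derivatives in $\omega$. Let $\Phi_1$ and $\Phi_2$ be the maximum and minimum of $\Phi$. Then
\begin{equation}\label{Kernel}
  \abs{K(z,z')} \lesssim \lambda^3(1+\lambda d)^{-1}\sum_{i=1,2}(1+\lambda\abs{\Phi_i})^{-2}.
\end{equation}
This is trivial if $\lambda d \le 1$. If $\abs{x-x'} \le \abs{t-t'}/2$, then $\abs{\Phi} \sim d$, and we integrate by parts three times in $\rho$. Otherwise $\Phi/d$ has exactly two critical points on the sphere, both uniformly nondegenerate. By stationary phase the $\omega$-integral equals $\sum_i e^{i\rho\Phi_i}b_i(\rho d)$, with symbols $b_i$ of order $-1$, and two integrations by parts in $\rho$ give \eqref{Kernel}.

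Each $\Phi_i$ is monotone in $t$ and in $t'$, with slope at least $1/2$ in absolute value. Hence the integral of $\abs{K}$ in either $t$ or $t'$ is $O(\lambda\abs{x-x'}^{-1})$. Apply Schur's test in time, and recall that convolution with $\abs{x}^{-1} \in L^{3,\infty}$ maps $L^{6/5,2}$ to $L^{6,2}$ \cite{ON}. This proves \eqref{Square}.

Now let $u,v$ be free waves. Decomposing each $f$ in \eqref{Lax} dyadically, we get $u = \sum_\lambda u^\lambda$ with
\begin{align*}
  \norm{u^\lambda}_Y + \norm{u^\lambda}_{L^\infty L^{3,1}} &\lesssim \lambda^{-1/2}c_\lambda,
  \\
  \norm{\partial_tu^\lambda}_Y + \norm{u^\lambda}_{L^\infty_{t,x}} &\lesssim \lambda^{1/2}c_\lambda,
\end{align*}
and $\sum c_\lambda^2 \lesssim \norm{u[s]}_{H^1 \times L^2}^2$. The $L^{3,1}$ bound comes from interpolating between $L^2$ and $L^\infty$. The remainder is included in $u^1$, using $L^2H^1 \subset L^2L^{6,2} \subset Y$. Decompose $v$ in the same way, with constants $c_\lambda'$. Since $L^{6,2}\cdot L^{6,2} \subset L^{3,1}$, for $\lambda \le \mu$ we have
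$$
  \norm{\int_{t_1}^{t_2}u^\mu\partial_tv^\lambda\,dt}_{L^{3,1}} \lesssim \norm{u^\mu}_Y\norm{\partial_tv^\lambda}_Y \lesssim (\lambda/\mu)^{1/2}c_\mu c_\lambda'.
$$
For $\lambda>\mu$ we integrate by parts in $t$. The new integral and the boundary terms are both $O((\mu/\lambda)^{1/2}c_\mu c'_\lambda)$. Summing over $\mu$ and $\lambda$ completes the proof.
\end{proof}

\section{Well-posedness for small finite-energy data}\label{SecLWP}

Here we prove Theorem \ref{ThmSmall}. In this section $d$ is the spatial exterior derivative, and $d^*$ is its adjoint for $h$. In temporal gauge, \eqref{YM} becomes
\begin{gather}
  \label{Evol}
  \partial_t^2A + d^*dA = \mathcal N(A) - k\,\partial_tA,
  \\
  \label{Con}
  \dv\partial_tA = -\mathcal M(A,A),
\end{gather}
where $k$ is a smooth matrix built from $\partial_th$, and
\begin{gather*}
  \mathcal N(A)_j = 2[A^l,\partial_lA_j] - [A^l,\partial_jA_l] + [\dv A,A_j] + [A^l,[A_l,A_j]] - \Gamma_{lj}^m[A^l,A_m],
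  \\
  \mathcal M(A,B) = h^{jl}[A_j,\partial_tB_l].
\end{gather*}
Here $\Gamma^m_{lj}$ are the Christoffel symbols of $h$.

Let $R = (1-\Delta_h)^{-1}$. By a Neumann series, $R = (1-\Delta)^{-1}\widetilde R(t)$, where $\widetilde R$ and its first two time derivatives are bounded on $H^m$ for $\abs{m} \le 1$, on $L^p$ for $3/2 \le p \le 4$, and hence on $L^{3,1}$. The kernel of $d(1-\Delta)^{-1}$ lies in $L^{3/2,\infty}$, so
\begin{equation}\label{Rbound}
  \norm{Rf}_{H^2 \cap W^{2,3}} + \norm{dRf}_{L^\infty} \lesssim \norm{f}_{L^2 \cap L^{3,1}},
\end{equation}
and the same holds for $\dot R$. A dot denotes the time derivative of an operator.

Split the potential as
$$
  A = u + d\psi, \qquad \psi = -R\dv A, \qquad u = \Pi A, \qquad \Pi = 1 + dR\dv.
$$
Then $\dv u = -\psi$, $\Pi d = dR$ on functions, and $\Pi d^* = d^*$ on two-forms. The operators $\Pi,\dot\Pi,\ddot\Pi$ are bounded on $L^2$ and $H^1$. We have $d^*dA = (d^*d+dd^*)u - d\psi$, so applying $\Pi$ to \eqref{Evol} gives, componentwise,
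\begin{equation}\label{Equ}
  Pu = \Pi\mathcal N(A) + \mathcal R(A), \qquad \norm{\mathcal R(A)(t)}_{L^2} \lesssim \norm{A[t]}_{H^1 \times L^2},
\end{equation}
with $\mathcal R$ linear. Next, $\dv\partial_tA = -(1-\Delta_h)\partial_t\psi - [\partial_t,\dv]u$, so \eqref{Con} gives
\begin{equation}\label{Eqpsi}
  \partial_t\psi = R\mathcal M(A,A) - \mathcal Ku, \qquad \mathcal K = R\,[\partial_t,\dv].
\end{equation}

On $J=[0,T]$ we use the norm
$$
  \norm{A}_{\Sol} = \norm{u}_X + \norm{\psi}_{L^\infty(H^2 \cap W^{2,3})} + \norm{d\psi}_{L^\infty_{t,x}} + \norm{\partial_td\psi}_{L^\infty L^2 \cap L^3L^{9/2}}.
$$
Negative times are treated in the same way. By \eqref{Str1}, Sobolev embedding and Lemma \ref{LemNull},
\begin{gather}
  \label{S1}
  \sup_t\norm{A[t]}_{H^1 \times L^2} + \norm{A}_{L^4W^{1/2,4} \cap L^3L^{18}} + \norm{\dv A}_{L^\infty L^3} \lesssim \norm{A}_{\Sol},
  \\
  \label{S2}
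  \norm{A^j\partial_jv}_{L^2_{t,x}} \lesssim \norm{A}_{\Sol}\norm{v}_X.
\end{gather}
We shall prove that, with $\Lambda = \norm{A}_{\Sol}+\norm{B}_{\Sol}$,
\begin{gather}
  \label{NonlinA}
  \norm{\Pi\mathcal N(A)-\Pi\mathcal N(B)}_{L^2_{t,x}} \lesssim (\Lambda+\Lambda^2)\norm{A-B}_{\Sol},
  \\
  \label{NonlinB}
  \norm{\mathcal M(A,B)}_{L^\infty L^{3/2} \cap L^3L^{9/5}} + \sup_t\norm{\int_0^t\mathcal M(A,B)\,ds}_{L^2 \cap L^{3,1}} \lesssim \norm{A}_{\Sol}\norm{B}_{\Sol}.
\end{gather}
For \eqref{NonlinA} it suffices to bound the multilinear forms making up $\mathcal N$. We write $B = u'+d\psi'$ for the splitting of $B$.

\subsection{Proof of \eqref{NonlinA} for $[A^l,\partial_jB_l]$}
As in \cite{KRS}, the $L^4$ Strichartz estimate suffices for this term. It is a sum of one-forms $f\,dv$, where $f$ and $v$ are controlled in $L^4W^{1/2,4}$ by \eqref{S1}. Write
$$
  f\,dv = \sum_{\mu \le \lambda}f_\lambda\,dv_\mu - \sum_{\mu<\lambda}v_\lambda\,df_\mu + d\sum_{\mu<\lambda}f_\mu v_\lambda.
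$$
By Schur's test with the kernel $(\mu/\lambda)^{1/2}$, the first sum is bounded pointwise by a constant times
$$
  \Bigl(\sum_\lambda\lambda\abs{f_\lambda}^2\Bigr)^{1/2}\Bigl(\sum_\mu\mu^{-1}\abs{dv_\mu}^2\Bigr)^{1/2}.
$$
The other two sums are estimated likewise. Since $\Pi$ and $\Pi d = dR$ are bounded on $L^2$, the Littlewood-Paley inequality gives
$$
  \norm{\Pi(f\,dv)}_{L^2_{t,x}} \lesssim \norm{f}_{L^4W^{1/2,4}}\norm{v}_{L^4W^{1/2,4}}.
$$

\subsection{Proof of \eqref{NonlinA} for the other terms}
The term $[A^l,\partial_lu'_j]$ is covered by \eqref{S2}. The terms $[A^l,\partial_l\partial_j\psi']$, $[\dv A,B_j]$ and $\Gamma^m_{lj}[A^l,B_m]$ are products of a factor in $L^\infty L^6$ and a factor in $L^\infty L^3$. In the cubic term we place all three factors in $L^\infty L^6$.

\subsection{Proof of \eqref{NonlinB}}
The first norm is bounded by H\"older's inequality and \eqref{S1}. This also bounds the time integral in $L^{3/2}$, so only its $L^{3,1}$ norm remains. Write
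$$
  \mathcal M(A,B) = \mathcal M(u,u') + \mathcal M(A,d\psi') + \mathcal M(d\psi,u').
$$
Lemma \ref{LemTime} applies to the first term. For the second, we use
\begin{equation}\label{Holder}
  \norm{fv}_{L^1L^{3,1}} \lesssim \norm{fv}_{L^1(L^{18/7} \cap L^{18/5})} \lesssim \norm{f}_{L^3(L^6 \cap L^{18})}\norm{v}_{L^3L^{9/2}}.
\end{equation}
In the third we integrate by parts in time. If the derivative falls on $d\psi$, we use \eqref{Holder} again. The boundary terms and the term with $\partial_th$ are $O(\abs{d\psi}\abs{u'})$, which is controlled in $L^2 \cap L^6 \subset L^{3,1}$ at each time.

\subsection{The a priori estimate}
Put $\norm{(a,e)}_* = \norm{a}_{H^1}+\norm{e}_{L^2}+\norm{\dv a}_{H^1}$. We claim that two smooth solutions $A,B$ on $[0,T]$, with $\Lambda$ sufficiently small, satisfy
\begin{equation}\label{Lip}
  \norm{A-B}_{\Sol} \lesssim \norm{A[0]-B[0]}_*.
\end{equation}
In this subsection $u,\psi$ denote the parts of $A-B$. Write $\delta$ for the right side of \eqref{Lip}, and $y(t)$ for the $\Sol$ norm of $A-B$ on $[0,t]$. By \eqref{Equ} and \eqref{NonlinA},
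\begin{equation}\label{uBound}
  \norm{u}_X \lesssim \delta + \Lambda y(T) + \int_0^Ty(t)\,dt.
\end{equation}
Let $m = \mathcal M(A,A)-\mathcal M(B,B)$. The embeddings $W^{1,3/2} \subset L^2$ and $W^{1,9/5} \subset L^{9/2}$, with \eqref{Eqpsi} and \eqref{NonlinB}, give
$$
  \norm{\partial_td\psi}_{L^\infty L^2 \cap L^3L^{9/2}} \lesssim \Lambda y(T) + \norm{u}_X.
$$

For the other norms of $\psi$, which are all dominated by the $L^\infty H^3$ norm, we integrate \eqref{Eqpsi}. First, $\norm{\psi(0)}_{H^3} \lesssim \delta$. Second, with $\overline m(t) = \int_0^tm\,ds$,
$$
  \int_0^tRm\,ds = R(t)\overline m(t) - \int_0^t\dot R\,\overline m\,ds,
$$
which contributes $O(\Lambda y(T))$ by \eqref{Rbound} and \eqref{NonlinB}. Third, since $u = R(u+Pu-\partial_t^2u)$,
$$
  \int_0^t\mathcal Ku\,ds = \int_0^t\left(\mathcal KR(u+Pu) + (\dot{\mathcal K}R+\mathcal K\dot R)\partial_tu\right)ds - \Bigl[\mathcal KR\,\partial_tu\Bigr]_0^t.
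$$
The operator $\mathcal KR$ and its time derivative map $L^2$ to $H^3$, so this is $O(\norm{u}_X)$ in $H^3$.

Thus $y(T)$ is bounded by the right side of \eqref{uBound}, and the same holds on every shorter interval. Absorbing $\Lambda y(T)$ and using Gr\"onwall's inequality, we obtain \eqref{Lip}. Taking $B=0$ and using continuity in $T$, we conclude that every smooth solution with $\norm{(a,e)}_*$ small satisfies
\begin{equation}\label{Apriori}
  \norm{A}_{\Sol} \lesssim \norm{(a,e)}_*
\end{equation}
for as long as it exists in $[0,2]$.

\subsection{Proof of \eqref{CovStr}}
We show more generally that if $A$ is smooth, $\Lambda = \norm{A}_{\Sol}$ is small, and $s$ is an endpoint of $J$, then
\begin{equation}\label{CovStr2}
  \norm{w}_{L^4_{t,x}} \lesssim \norm{w[s]}_{\mathcal H} + \norm{\Dir_A^2w}_{L^{4/3}_{t,x}}.
\end{equation}
Let $\mathcal A^j = [A^j,\cdot\,]$. By the Weitzenb\"ock formula, in components,
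$$
  \Dir_A^2w = Pw - 2\mathcal A^j\partial_jw + \gamma^\mu\partial_\mu w + Ww.
$$
Here $\gamma^\mu$ depends only on the metric and is $O(\eta)$ in $C^1$, while
$$
  \abs{W} \lesssim \abs{\partial_{t,x}A} + \abs{A}^2 + \abs{A} + \eta 1_{\abs{x} \le 4},
$$
so that $\norm{W}_{L^2_{t,x}} \lesssim \Lambda+\eta$. The main part of $\mathcal A^j\partial_jw$ is
$$
  \Theta w = \sum_\lambda\mathcal A^j_{<\lambda/8}\,\partial_jw_\lambda.
$$
Indeed, the difference is $\sum_{\lambda \le 8\mu}\mathcal A^j_\mu\partial_jw_\lambda$. This is bounded pointwise by a constant times $(\sum\mu^2\abs{\mathcal A_\mu}^2)^{1/2}(\sum\lambda^{-2}\abs{\partial_xw_\lambda}^2)^{1/2}$, whence
\begin{equation}\label{Para}
  \norm{\mathcal A^j\partial_jw-\Theta w}_{L^{4/3}_{t,x}} \lesssim \Lambda\norm{w}_{L^4_{t,x}}.
\end{equation}

By \eqref{S2}, \eqref{S1} and \eqref{Str1},
$$
  \norm{\mathcal A^j_{<\lambda/8}\partial_jw_\lambda}_{L^2_{t,x}}
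  \le \norm{\mathcal A^j\partial_jw_\lambda}_{L^2_{t,x}} + \norm{\mathcal A_{\ge\lambda/8}}_{L^4_{t,x}}\norm{\partial_xw_\lambda}_{L^4_{t,x}}
  \lesssim \Lambda\norm{w_\lambda}_X.
$$
If $w$ is a free wave, then $\sum\lambda^{-1}\norm{P(w_\lambda)(t)}_{L^2}^2 \lesssim \norm{w(t)}_{H^{1/2}}^2$. To see this, commute $P$ with the multiplier $w \mapsto \sum\pm\lambda^{-1/2}w_\lambda$, which has order $-1/2$ uniformly in the signs, and average over the signs. The terms of $\Theta w$ have frequency $\sim\lambda$, so for free waves
$$
  \norm{\Theta w}_{L^2H^{-1/2}}^2 \lesssim \Lambda^2\sum_\lambda\lambda^{-1}\norm{w_\lambda}_X^2 \lesssim \Lambda^2\norm{w[s]}_{\mathcal H}^2.
$$
It follows that for general $w$,
\begin{equation}\label{Theta}
  \norm{\Theta w}_{L^2H^{-1/2}} \lesssim \Lambda\left(\norm{w[s]}_{\mathcal H} + \norm{Pw}_{L^{4/3}_{t,x}+L^1H^{-1/2}}\right).
\end{equation}
For a source in $L^1H^{-1/2}$ this is Minkowski's inequality. For a source in $L^{4/3}_{t,x}$, the Duhamel integral taken over all of $J$ is a free wave controlled in $\mathcal H$, by \eqref{Str2}. Since $\Theta$ acts at fixed time and $4/3<2$, the Christ-Kiselev lemma \cite{CK} gives the same bound for the retarded integral.

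Combining \eqref{Str2}, \eqref{Para} and \eqref{Theta}, we see that the quantity $y$ in parentheses in \eqref{Theta} satisfies
$$
  y \lesssim \norm{w[s]}_{\mathcal H} + \norm{\Dir_A^2w}_{L^{4/3}_{t,x}} + (\Lambda+\eta)y.
$$
The last term can be absorbed, and then \eqref{Str2} gives \eqref{CovStr2}.

\subsection{Existence of smooth solutions}
Let $(a,e) \in H^\infty$ with $\norm{(a,e)}_*$ small. In temporal gauge, $(A_j,E_j,F_{jk})$ solves a semilinear symmetric hyperbolic system with polynomial nonlinearity. This system propagates both \eqref{Gauss} and the relation between $A_j$ and $F_{jk}$. So there is a smooth local solution, which continues as long as $A$ and $F$ stay bounded \cite[Chapter 16]{Tay3}. Since $\partial_tA = E$, it suffices to bound $F$.

We have $\Dir_A^2F=0$, so \eqref{Apriori} and \eqref{CovStr2} bound $F$ in $L^4_{t,x}$ on the whole interval of existence. Put $P_A = D_0^2-h^{jk}D_jD_k$. Componentwise,
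$$
  \abs{P_AF} \lesssim \abs{DF}+\abs{F}+\abs{F}^2, \qquad \abs{P_ADF} \lesssim \abs{D^2F}+(1+\abs{F})(\abs{F}+\abs{DF}).
$$
The energy inequality for $P_A$ says that $y = \norm{w}_{L^2}+\norm{Dw}_{L^2}$ obeys
$$
  y(t) \lesssim y(0) + \int_0^t\left(y+\norm{P_Aw}_{L^2}+\norm{\abs{F}\abs{w}}_{L^2}\right)ds.
$$
Taking $w=F$ bounds $DF$ in $L^\infty L^2$. By Kato's inequality $\abs{\partial\abs{w}} \le \abs{Dw}$ and Sobolev embedding, $F$ is then bounded in $L^\infty L^6$. Next take $w=DF$, and use
$$
  \norm{\abs{F}\abs{DF}}_{L^2} \le \norm{F}_{L^6}\norm{DF}_{L^3} \lesssim \norm{F}_{L^6}\left(\norm{DF}_{L^2}+\norm{D^2F}_{L^2}\right).
$$
This bounds $D^2F$ in $L^\infty L^2$, and hence $\abs{F}$ in $L^\infty W^{1,6} \subset L^\infty_{t,x}$. The solution is therefore smooth on all of $S$.

\subsection{Conclusion of the proof: The residual gauge freedom}
It remains to remove the condition on $\dv a$ and to pass to rough data. The map
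$$
  H^2 \times H^1 \ni (\theta,a) \mapsto \dv(e^\theta\cdot a)+\theta \in L^2,
$$
where $\theta$ is $\mathfrak g$-valued and $\dv$ is taken at $t=0$, is smooth because $H^2(\R^3)$ is an algebra acting on $H^1$. Its $\theta$-derivative at the origin is $1-\Delta_h$. For small $a$, the implicit function theorem gives a zero $\theta(a)$, continuous in $a$, with $\norm{\theta}_{H^2} \lesssim \norm{a}_{H^1}$. The transformed potential has divergence $-\theta$. Thus the transformed data are small in $\norm{\cdot}_*$, and depend continuously in this norm on $(a,e) \in H^1 \times L^2$.

If $a \in H^\infty$, then $\theta \in H^\infty$. Indeed, the equation expresses $\Delta_h\theta$ as a polynomial of degree two in $d\theta$, with coefficients smooth in $(x,\theta)$. From $d\theta \in L^6$ we get $\theta \in W^{2,3}$, then $\theta \in W^{2,6}$ and $d\theta \in L^\infty$, and then all higher derivatives by induction.

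For small $H^\infty$ data we solve with the transformed data and apply $e^{-\theta}$. This preserves the temporal gauge, since $\theta$ is independent of $t$. The estimate \eqref{CovStr} is gauge invariant, so it follows from \eqref{CovStr2}. By \eqref{Lip}, the solution map extends continuously to all small data which are limits of $H^\infty$ data, and the limits solve \eqref{YM}.

Finally, all small data are such limits. With $\mathcal E^j = \sqrt h\,e^j$, the constraint is equivalent to
$$
  \mathcal E = \mathcal E^{\rm df} - \nabla\Delta^{-1}[a_j,\mathcal E^j],
$$
where $\mathcal E^{\rm df} \in L^2$ has zero Euclidean divergence. The last term is $O(\norm{a}_{L^3}\norm{\mathcal E}_{L^2})$ in $L^2$. So for small $a$ the equation determines $\mathcal E$ as a continuous function of $(a,\mathcal E^{\rm df})$. Approximate $a$ by $C_c^\infty$ potentials and mollify $\mathcal E^{\rm df}$. The corresponding $\mathcal E$ lie in $H^\infty$, by iterating the equation. This completes the proof of Theorem \ref{ThmSmall}.

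\section{Unconditional uniqueness}\label{SecUnique}

Here we prove Theorem \ref{ThmUnique}. We put both solutions in Uhlenbeck's gauge on a small space-time ball. The difference of the potentials is then controlled in $L^4$ by the difference of the curvatures in $W^{-1,4}$, and the latter is estimated by duality from \eqref{CovStr}. In this way no dispersive estimate is needed for $A'$.

\subsection{Reduction to a local statement}
On almost every line $x = \text{const}$, define $U$ by $\partial_tU = -A_0'U$ and $U=1$ at $t=t_0$. It suffices to prove that
\begin{equation}\label{GaugeEq}
  dU = UA-A'U
\end{equation}
in the sense of distributions for $t>t_0$, where $d$ is now the space-time differential. Indeed, \eqref{GaugeEq} gives $U \in W^{1,4}_{\rm loc}$, then $U \in H^2_{\rm loc}$, and $A' = U\cdot A$. If $A'$ is temporal, then $U=1$.

We may assume that $A_0'$ has zero trace at $t=t_0$. For by the trace theorem there is a $\mathfrak g$-valued $\theta \in H^2_{\rm loc}(O)$ with $\theta=0$ and $\partial_t\theta=A_0'$ at $t=t_0$, and we can replace $A'$ and $U$ by $e^\theta\cdot A'$ and $e^\theta U$. Here $e^\theta \in H^2_{\rm loc}$, since the exponential map has bounded derivatives on $\mathfrak g$.

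Let $Z$ be the set of points of $O$ having no neighborhood on which \eqref{GaugeEq} holds. Suppose $Z \ne \emptyset$, and take $p,\tau$ from Lemma \ref{LemTouch}. Near $p$, we identify $A$ with a solution on $S$ from Theorem \ref{ThmSmall}. If $t(p)=t_0$, put $A'=A$ and $U=1$ for $t<t_0$. The traces match, and the boundary terms in \eqref{Weak} from the two sides cancel. So in all cases $A'$ is an $H^1$ solution on a full neighborhood of $p$, and \eqref{GaugeEq} holds where $\tau<0$.

Choose coordinates $y=(y^0,y')$ centered at $p$, with $y^0$ a positive multiple of $\tau$, in which $g(p)$ is the Minkowski metric. Let $K$ be the open Euclidean ball in these coordinates with radius $r$ and center $(-9r/10,0)$, and let $K^- = K \cap \{y^0<0\}$. Note that $p \in K$. In what follows, implicit constants are independent of $r$, unlabeled Lebesgue norms are over $K$, and
$$
  \epsilon_r = \norm{F}_{L^2}+\norm{F'}_{L^2}+r^{1/2},
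$$
which tends to zero with $r$.

For small $r$, Theorem \ref{ThmUhl} gives gauges $\tilde A = U_1\cdot A$ and $\tilde A' = U_2\cdot A'$ on $K$. By scale invariance, $\|\tilde A\|_{L^4}+\|\tilde A'\|_{L^4} \lesssim \epsilon_r$. We are free to multiply $U_2$ on the left by a constant in $G$. Set
$$
  b = \tilde A'-\tilde A, \qquad \Xi = \tilde F'-\tilde F, \qquad V = U_2UU_1^{-1} \quad\text{on $K^-$}.
$$
We shall prove that for a suitable choice of the constant,
\begin{gather}
  \label{Vbound}
  \norm{V-1}_{L^{12}(K^-)} \lesssim r^{1/3}\norm{b}_{L^4},
  \\
  \label{Xibound}
  \abs{\int\angles{\Xi,\varphi}} \lesssim \epsilon_r\norm{b}_{L^4}\norm{\partial\varphi}_{L^{4/3}} \qquad\text{for all two-forms $\varphi \in C_c^\infty(K)$}.
\end{gather}
Since $\norm{\varphi}_{L^{4/3}} \lesssim r\norm{\partial\varphi}_{L^{4/3}}$, it does not matter in \eqref{Xibound} whether the pairing is that of $g$ or the Euclidean one, nor which of the two coordinate systems is used.

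\subsection{Proof of \eqref{Vbound}}
On $K^-$ we have $\tilde A' = V\cdot\tilde A$, that is,
$$
  dV = [V-1,\tilde A]-bV.
$$
Let $\overline V$ be the mean of $V$ over $K^-$, and $c$ a point of $G$ nearest to $\overline V$. Then $\abs{V-c} \le 2|V-\overline V|$. Replacing $U_2$ by $c^{-1}U_2$, we may assume $c=1$. The Sobolev-Poincar\'e inequality now gives
$$
  \norm{V-1}_{L^{12}(K^-)} \lesssim \norm{dV}_{L^3(K^-)} \lesssim \epsilon_r\norm{V-1}_{L^{12}(K^-)}+\norm{b}_{L^3},
$$
and \eqref{Vbound} follows by absorption and H\"older's inequality.

\subsection{Proof of \eqref{Xibound}}
Let $\zeta(y^0)$ be a cutoff with $\zeta=0$ for $y^0 \le -r/10$, $\zeta=1$ for $y^0 \ge -r/20$, and $\abs{d\zeta} \lesssim r^{-1}$. On $K^-$ we have $\tilde F' = V\tilde FV^{-1}$, hence
\begin{equation}\label{Past}
  \abs{\Xi} \lesssim \abs{V-1}\abs{F}.
\end{equation}
To estimate $(1-\zeta)\Xi$ we use the coordinates $(t,x)$ of $S$, in which $F \in L^\infty L^2$ and $K$ lies in a time interval of length $O(r)$. By \eqref{Vbound} and the embedding $\dot W^{1,4/3}(\R^3) \subset L^{12/5}(\R^3)$,
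\begin{align*}
  \abs{\int\angles{(1-\zeta)\Xi,\varphi}}
  &\lesssim \norm{1_{K^-}(V-1)}_{L^4L^{12}}\norm{F}_{L^\infty L^2}\norm{\varphi}_{L^{4/3}L^{12/5}}
  \\
  &\lesssim r^{1/6}r^{1/3}\norm{b}_{L^4}\norm{\partial\varphi}_{L^{4/3}}.
\end{align*}

Now consider $\zeta\Xi$. The Bianchi identity holds for $H^1$ connections, by approximation, so $\Dir_{\tilde A}\tilde F = \Dir_{\tilde A'}\tilde F'=0$. Hence $|\Dir_{\tilde A}\Xi| \lesssim \abs{b}\abs{F'}$. Also, \eqref{Vbound} gives $\norm{V-1}_{L^4(K^-)} \lesssim r\norm{b}_{L^4}$. Using \eqref{Past} for the term containing $d\zeta$, we obtain
\begin{equation}\label{Source}
  \norm{\Dir_{\tilde A}(\zeta\Xi)}_{L^{4/3}} \lesssim \epsilon_r\norm{b}_{L^4}.
\end{equation}
We combine this with the following dual form of \eqref{CovStr}.

\begin{lemma}\label{LemDual}
Suppose that $\Psi \in L^2(K)$ vanishes for $y^0<-r/10$, and that $\Dir_A\Psi \in L^{4/3}(K)$. Then for all $\varphi \in H^1$ with compact support in $K$,
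$$
  \abs{\int\angles{\Psi,\varphi}_g\,dv_g} \lesssim \norm{\Dir_A\Psi}_{L^{4/3}}\norm{\Dir_A\varphi}_{L^{4/3}}.
$$
\end{lemma}

\begin{proof}
By density we may take $\varphi$ smooth. Theorem \ref{ThmSmall} provides smooth solutions $A_n \to A$ in $L^4(S)$ satisfying \eqref{CovStr}. Solve the linear wave equation $\Dir_{A_n}^2v_n=\varphi$ on $S$ with zero data at $t=2$, and put $w_n = \Dir_{A_n}v_n$. Then $w_n$ is supported in $J^-(\operatorname{supp}\varphi)$, and
$$
  \Dir_{A_n}w_n=\varphi, \qquad \norm{w_n}_{L^4(S)} \lesssim \norm{\Dir_{A_n}\varphi}_{L^{4/3}}.
$$

The cap $\partial K \cap \{y^0 \ge -r/10\}$ is a graph $y^0=f(y')$ over $\abs{y'} \le 3r/5$, with $\abs{\nabla f} \le 3/4$. Extend $f$ by the constant $-r/10$. The function $y^0-f(y')$ is negative on $K$ and zero on the cap, and it increases along future causal curves near $p$. Causal curves joining points of $\overline K$ stay within distance $O(r)$ of $p$. So for small $r$ the support of $w_n$ misses the cap, and therefore meets $\overline K \cap \{y^0 \ge -r/10\}$ in a compact subset of $K$. We may thus integrate by parts:
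\begin{align*}
  \abs{\int\angles{\Psi,\varphi}_g\,dv_g} &= \abs{\int\angles{\Dir_{A_n}\Psi,w_n}_g\,dv_g}
  \\
  &\lesssim \left(\norm{\Dir_A\Psi}_{L^{4/3}}+\norm{A_n-A}_{L^4}\norm{\Psi}_{L^2}\right)\norm{\Dir_{A_n}\varphi}_{L^{4/3}}.
\end{align*}
Now let $n \to \infty$.
\end{proof}

Conjugation by $U_1$ preserves compactly supported $H^1$ forms, so the lemma also holds with $\tilde A$ in place of $A$. Apply it to $\Psi=\zeta\Xi$. By Sobolev embedding in four dimensions, $\norm{\varphi}_{L^2} \lesssim \norm{\partial\varphi}_{L^{4/3}}$, and hence
$$
  \norm{\Dir_{\tilde A}\varphi}_{L^{4/3}} \lesssim \norm{\partial\varphi}_{L^{4/3}}+\|\tilde A\|_{L^4}\norm{\varphi}_{L^2} \lesssim \norm{\partial\varphi}_{L^{4/3}}.
$$
In view of \eqref{Source}, this proves \eqref{Xibound}.

\subsection{Conclusion of the proof}
All pairings are now Euclidean. We have $\abs{db-\Xi} \lesssim (|\tilde A|+|\tilde A'|)\abs{b}$, so $\norm{db-\Xi}_{L^2} \lesssim \epsilon_r\norm{b}_{L^4}$. Therefore \eqref{Xibound} also holds with $db$ in place of $\Xi$.

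Let $\beta \in C_c^\infty(K)$ be a divergence-free one-form. The Bogovski\u{\i} operator for differential forms \cite{CM} gives a two-form $\varphi \in C_c^\infty(K)$ with $d^*\varphi=\beta$ and $\norm{\partial\varphi}_{L^{4/3}} \lesssim \norm{\beta}_{L^{4/3}}$, with a scale invariant constant. Thus
\begin{equation}\label{Final}
  \abs{\int\angles{b,\beta}} = \abs{\int\angles{db,\varphi}} \lesssim \epsilon_r\norm{b}_{L^4}\norm{\beta}_{L^{4/3}}.
\end{equation}
By the Helmholtz decomposition on a ball \cite[Section III.1]{Ga}, $L^{4/3}(K)$ is the topological direct sum of the closure of such $\beta$ and the space of gradients. The form $b$ annihilates gradients, since it has zero divergence and zero normal component. Hence \eqref{Final} gives $\norm{b}_{L^4} \lesssim \epsilon_r\norm{b}_{L^4}$, and $b=0$ when $r$ is small.

It follows that $U_2^{-1}U_1$ satisfies \eqref{GaugeEq} on $K$, and by \eqref{Vbound} it equals $U$ on $K^-$. Both functions solve $\partial_tU=-A_0'U$ on almost every line $x=\text{const}$, and every point near $p$ is joined to $K^-$ within $K$ by a segment of such a line. So they agree near $p$, which contradicts $p \in Z$. This proves Theorem \ref{ThmUnique}.

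\end{document}
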